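\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{named}[1]{\medskip\noindent\textbf{#1.}\itshape}{\par\medskip}

\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\csp}{\mathsf{CSP}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\sdp}{\mathrm{sdp}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\bits}{\{\pm1\}}

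\begin{document}

\title{Optimal hardness for satisfiable CSPs\\ by repairing Unique Games reductions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for every Boolean CSP whose predicates are monotone functions of literals, the basic semidefinite program gives the best possible approximation on \emph{satisfiable} instances, unless $\NP\subseteq\mathsf{BPP}$. The same holds for predicates whose solution sets are connected and contain a Hamming ball of radius two. We also show that satisfiable two-variable games with $q$ labels, each compatible with at most three others, are hard to approximate within $q^{-\Omega(1)}$.
\end{abstract}

\section{Introduction}

For constraint satisfaction problems (CSPs) that are promised to be almost satisfiable, the limits of efficient approximation are now known. A proof of Khot's Unique Games Conjecture~\cite{Kho02} has recently appeared~\cite{Ope26a}, and so by Raghavendra's theorem~\cite{Rag08} it is $\NP$-hard, for every CSP, to improve on the basic semidefinite program (SDP). This theory gives no hardness for instances that are exactly satisfiable. Its reductions always leave a few constraints violated, and for linear equations or Unique Games the loss is unavoidable.

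Khot's $d$-to-$1$ Conjectures were meant to serve as the starting point for satisfiable instances. Say that an algorithm \emph{$(c,s)$-decides} a CSP if it tells instances of optimum at least $c$ from those of optimum below $s$. Austrin, O'Donnell, and Wright~\cite{AOW12} showed that $(1,\frac{23}{24}+\eps)$-deciding $2$-to-$1$ Label Cover is $\NP$-hard. Arbitrarily small soundness was reached first with imperfect completeness, in a line of work ending with~\cite{KMS18}. It has now been reached with perfect completeness, by Fei, Minzer, and Wang for $d=4$~\cite{FMW26} and by OpenAI for $d=2$~\cite{Ope26b}.

Two things one hoped for have not followed. The first is a general theorem locating the thresholds of satisfiable CSPs. Tight results are known for particular predicates, such as \textsf{3Sat}~\cite{Has01} and Not-Two~\cite{Has14}, but there is no known way to compose a general dictatorship test with $2$-to-$1$ Label Cover. Braverman, Khot, Lifshitz, and Minzer~\cite{BKLM21} do convert a broad class of tests with perfect completeness into hardness results. They need the stronger Rich $2$-to-$1$ Conjecture of~\cite{BKM21}, which is open. Bhangale, Khot, and Minzer (see~\cite{BKM24}) have developed algorithms and matching dictatorship tests for large classes of satisfiable CSPs, and turning those tests into hardness meets the same difficulty.

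The second is quantitative. The authors of~\cite{AOW12} remarked that nobody knew how to profit from large label sets. We now know that the soundness tends to zero as the label set grows. To our knowledge, however, a polynomial rate has not been shown for any fixed $d$; the quantitative consequences drawn in~\cite{FMW26} involve iterated logarithms.

\subsection{Our results}\label{sec:results}

For a finite set $\calP$ of Boolean predicates, let
\[
s(\calP)=\lim_{\eta\to0^+}\ \inf\{\opt(\calI) : \calI \text{ is an instance of } \csp(\calP) \text{ with } \sdp(\calI)\ge 1-\eta\}.
\]
Given a satisfiable instance, the rounding algorithm of Raghavendra and Steurer~\cite{RS09} finds an assignment of value $s(\calP)-\eps$. We prove that this is optimal for two classes of CSPs, neither of which is required to have any symmetry.

A predicate is \emph{unate} if it is a monotone function of literals. Clauses of any width and all linear threshold predicates are unate. The second class, the \emph{supple} predicates, is defined in Section~\ref{sec:problems}. It includes every predicate whose solutions form a connected subgraph of the cube and contain a Hamming ball of radius two. It also includes every symmetric predicate that accepts three consecutive Hamming weights and no isolated one.

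\begin{theorem}\label{thm:main}
Let $\calP$ be a finite set of Boolean predicates which are all unate or all supple. For all $\eps>0$, it is $\NP$-hard under randomized reductions to $(1,s(\calP)+\eps)$-decide $\csp(\calP)$.
\end{theorem}

For these CSPs, then, exact satisfiability is worth no more to an algorithm than near-satisfiability. For instance, the basic SDP is optimal for satisfiable Max-Sat with clauses of mixed widths up to any fixed bound. Also, a unate or supple predicate that is approximation resistant stays so on satisfiable instances. This applies in particular when it supports a pairwise independent distribution with uniform marginals, the condition of Austrin and Mossel~\cite{AM09}.

Our second result concerns label set size. Say that a bipartite two-variable CSP, or \emph{game}, has \emph{degree} $d$ if in each constraint, each label on either side is compatible with at most $d$ labels on the other.

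\begin{theorem}\label{thm:games}
There is a $c>0$ such that for infinitely many $q$, it is $\NP$-hard under randomized reductions to $(1,q^{-c})$-decide games of degree $3$ with at most $q$ labels. For every $\alpha\in(0,1)$, the same holds with soundness $q^{-1+\alpha}$ and degree $O(\alpha^{-2})$.
\end{theorem}

The exponent cannot exceed $1$, since arc consistency followed by a random labeling achieves $1/q$.

Here is the idea behind both theorems. We run the usual reduction from Unique Games, keep a sparse random sample of its constraints, and show that the intended assignment can be \emph{repaired}. The sample looks locally like a tree. We fix a violated constraint by changing one variable, which may force changes to its neighbors, and so on. Two things are needed for this to work. The violated constraints must be scattered, which the Unique Games Theorem does not promise; we arrange it in Lemma~\ref{lem:spread}. And the changes must die out within a bounded distance. For this we give each variable a hidden \emph{depth}, so that it can be flipped by disturbing only shallower variables. Most of the work lies in equipping an arbitrary SDP solution with depths without helping a cheating prover.

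Several ingredients are borrowed. Sparsifying by cloning and sampling is due to Trevisan~\cite{Tre01}. Bounded rearrangements on trees come from the study of frozen variables in random CSPs~\cite{AR06,Sem08}, and peeling a locally sparse graph is familiar from~\cite{ABLT06}. Choosing a noise rate among many scales is H{\aa}stad's device~\cite{Has01}, and hiding an ordering at a random scale comes from work on ordering problems~\cite{CMM07,GHMRC11}. Perturbing biases by the SDP's Gaussians, and finding a gap in the sizes of its probabilities, are techniques from robust rounding~\cite{CMM09,BK16}.

We should also say what is not proved. The Rich $2$-to-$1$ Conjecture remains open. The games in Theorem~\ref{thm:games} are not projection games, nor are their constraints disjoint unions of complete bipartite blocks. Theorem~\ref{thm:main} does not cover predicates with isolated solutions, such as $1$-in-$3$; some such restriction is necessary because of parity. Our reductions have two-sided error and are far from quasilinear in size. Finally, they use the preprint~\cite{Ope26a} as a black box. Without it, both theorems are consequences of the Unique Games Conjecture.

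\subsection{Organization}

Section~\ref{sec:prelims} defines repairable tests and states the theorem that turns them into hardness results. Section~\ref{sec:boolean} builds the test for Theorem~\ref{thm:main}, and Section~\ref{sec:games} builds those for Theorem~\ref{thm:games}. The reduction from Unique Games is in Section~\ref{sec:reduction}.

\section{Preliminaries}\label{sec:prelims}

We identify a predicate with its set of satisfying tuples, and regard negations as part of the predicate. To lighten notation we write as if all predicates had the same arity $r$. Constants hidden by $O(\cdot)$ depend only on $r$, and $\eps$ is always small in terms of $r$.

\subsection{Definitions of problems}\label{sec:problems}

An instance $\calI$ of $\csp(\calP)$ is a probability distribution on constraints, each applying a predicate from $\calP$ to distinct variables. The largest probability with which an assignment satisfies a random constraint is $\opt(\calI)$.

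\paragraph{The basic SDP:} A solution for a Boolean instance consists of numbers $b_v$, a centered Gaussian vector $(g_v)$ indexed by the variables, and a distribution $\mu_C$ on $\bits^r$ for each constraint $C$. If $C$ has variables $v_1,\dots,v_r$, then $\mu_C$ must have mean $(b_{v_j})_j$ and the same covariance matrix as $g_C=(g_{v_j})_j$. This is the usual relaxation, with its positive semidefinite matrix read as a covariance. The value of a solution is the average mass that $\mu_C$ gives to the predicate of $C$, and $\sdp(\calI)$ is the maximum value.

\begin{theorem}[\cite{RS09}]
For all $\eps>0$ there is a polynomial-time algorithm that finds an assignment of value at least $s(\calP)-\eps$ in any satisfiable instance of $\csp(\calP)$.\footnote{The algorithm merges variables with nearby vectors. To keep the variables of each constraint distinct, first color the variables at random with many colors, merge only within colors, and drop the few constraints that repeat a color.}
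\end{theorem}

\paragraph{Supple predicates:} An ordering of the coordinates \emph{releases} a point $a\in P$ if for every coordinate $j$ there is a \emph{witness} in $P$ that differs from $a$ at $j$ and agrees with $a$ on all later coordinates. Let $P^j\subseteq\bits^{r-1}$ consist of the settings of the coordinates other than $j$ which satisfy $P$ for both values of coordinate $j$.

\begin{definition}
$P$ is \emph{supple} if every point of $P$ is released by some ordering, and for every $j$ some point of the predicate $P^j$ is released by some ordering.
\end{definition}

\begin{proposition}
The examples of supple predicates given in Section~\ref{sec:results} are supple.
\end{proposition}
\begin{proof}
Suppose $P$ is connected and contains a ball of radius two. From any $a\in P$ there is a walk in $P$ that flips every coordinate, and the order of first flips releases $a$. The center of the ball gives a point of $P^j$ all of whose neighbors are in $P^j$.

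Suppose $P$ is symmetric and accepts weights $k$ and $k+1$. A point of weight $k$ is released by putting its false coordinates first, and a point of weight $k+1$ by putting its true ones first. If $P$ accepts three consecutive weights, then $P^j$ accepts two, and the same argument applies to it.
\end{proof}

\paragraph{Unique Games:} We view a unique game as a reversible random walk. It has a distribution on directed edges, invariant under reversal, with vertex marginal $\mathsf p$. Each edge $e$ carries a permutation $\pi_e$ of $[R]$, and its reversal carries the inverse. A labeling $A$ \emph{violates} $e=(u,v)$ if $\pi_e(A(u))\ne A(v)$. The \emph{value} is the maximum over pairs of labelings $A,A'$ of $\Pr[\pi_e(A(u))=A'(v)]$. Directing the edges of an unweighted bipartite instance both ways puts the Unique Games Theorem in the following form.

\begin{theorem}[\cite{Ope26a}]\label{thm:ug}
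For all $\eps_0,\delta_0>0$ there is an $R$ for which it is $\NP$-hard to distinguish unique games in which some labeling violates at most an $\eps_0$ fraction of the edges from those of value at most $\delta_0$. The vertex weights are at least inverse polynomial.
\end{theorem}

\subsection{Tests}

A \emph{test} for $\calP$ has a finite set $\calT$ of \emph{types}. A type $t$ has a finite set $X_t$ of \emph{states}, a distribution $\nu_t$ of full support on $X_t$, and a map $\val$ from states to values of the CSP. (For games, each side has its own values.) The test is a distribution on finitely many \emph{checks} $(P,t_1,\dots,t_r,\mu)$. Here $P\in\calP$, and $\mu$ is a distribution on $\prod_j X_{t_j}$ with marginals $\nu_{t_j}$, whose support is mapped into $P$ by $\val$.

A \emph{strategy} gives, for some $R$ and each type $t$, a function $F_t$ from $X_t^R$ to distributions on values. To run it, draw a check, draw $(x^1,\dots,x^r)\sim\mu^{R}$, and draw a value from each $F_{t_j}(x^j)$ independently. Its \emph{value} is the probability that the result satisfies $P$. Write $F=\sum_{I\subseteq[R]}F_I$ for the Efron--Stein decomposition, and $\Inf_i^{\le K}(F)=\sum_{I\ni i,\,|I|\le K}\|F_I\|_2^2$. The test has \emph{soundness} $s$ if there are $K$ and $\iota>0$ such that every strategy with $\Inf_i^{\le K}(F_t)\le\iota$ for all $i,t$ has value at most $s$.

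A \emph{planted tree} is a finite instance whose constraint--variable incidence graph is a tree, with a type and a state for each variable. Each constraint must come from a check with the types of its variables, and their states must form a tuple in the support of that check's $\mu$. Applying $\val$ gives a satisfying assignment, which we call \emph{planted}.

\begin{definition}
A test is \emph{repairable} if there is an $L$ with the following property. Take any planted tree, any variable $u$, and any value $c$ for $u$. Then some satisfying assignment gives $u$ the value $c$ and agrees with the planted one at distance more than $L$ from $u$. Throughout this definition, a variable of type $t$ takes only values in $\val(X_t)$.
\end{definition}

\begin{theorem}\label{thm:repair}
If $\calP$ has a repairable test with soundness $s$, then for all $\eps>0$ it is $\NP$-hard under randomized reductions to $(1,s+\eps)$-decide $\csp(\calP)$.
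\end{theorem}

\subsection{Analytic tools}

In the Boolean case we identify a distribution on values with its mean, and extend $P$ to a multilinear function $[-1,1]^r\to[0,1]$. We write $T_\rho$ for the noise operator on a finite product space and $U_\rho$ for its Gaussian counterpart. Both multiply the degree-$k$ part of a function by $\rho^k$. Since $P$ is affine in each argument with slope at most $1$ in absolute value, we have:

\begin{fact}\label{fact:replace}
Replacing one random argument $F$ of $P$ by $F'$ changes $\E P$ by at most $\|\E[F-F'\mid Z]\|_2$, for any random variable $Z$ that determines the other arguments.
\end{fact}

\begin{theorem}[Invariance principle~\cite{Mos10,IM12}]\label{thm:invariance}
Fix a distribution $\mu$ on a finite set $\prod_j X_j$ and $\xi,\eps>0$. For each $j$ fix an orthonormal basis of the mean-zero functions on $X_j$, and let $A$ be the covariance matrix of all these functions under $\mu$. There are $K$ and $\iota>0$ for which the following holds. Let $F_j:X_j^R\to[-1,1]$ have all $\Inf_i^{\le K}(F_j)\le\iota$. Let $H_j$ be the multilinear polynomial expressing $T_{1-\xi}F_j$ in the chosen basis, with its values truncated to $[-1,1]$. Then
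\[
\bigl|\E P\bigl((T_{1-\xi}F_j(x^j))_j\bigr)-\E P\bigl((H_j(G_j))_j\bigr)\bigr|\le\eps,
\]
where $(G_1,\dots,G_r)$ consists of $R$ independent samples of $N(0,A)$.
\end{theorem}

\begin{fact}\label{fact:interp}
Let $G_1,\dots,G_r$ be jointly Gaussian standard vectors, and let $H_j$ be locally Lipschitz and $[-1,1]$-valued with $\E|\nabla H_j|^2\le W$. Passing to another such joint law, in which each cross-covariance matrix differs by at most $\delta$ in operator norm, changes $\E P((H_j(G_j))_j)$ by at most $r^2\delta W$.
\end{fact}
\begin{proof}
Interpolate linearly between the covariance matrices $A$ and $A'$. By Gaussian integration by parts, the derivative of the expectation is $\sum_{i<j}\E[\partial_i\partial_jP\cdot\langle\nabla H_i,(A'-A)_{ij}\nabla H_j\rangle]$. Now apply Cauchy--Schwarz.
\end{proof}

The last tool is the bound of~\cite[Theorem~3.1]{DMR09}, combined with Gaussian hypercontractivity.

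\begin{theorem}\label{thm:dmr}
Let $W$ be a symmetric Markov operator on a finite set $X$, with norm $\rho<1$ on mean-zero functions. For all $\eps>0$ there are $K$ and $\iota>0$ such that any $f,f':X^R\to[0,1]$ with all influences $\Inf_i^{\le K}$ at most $\iota$ satisfy $\langle f,W^{\otimes R}f'\rangle\le(\E f\cdot\E f')^{1/(1+\rho)}+\eps$.
\end{theorem}

\section{Boolean hardness}\label{sec:boolean}

\begin{named}{Theorem~\ref{thm:main} (restated)}
If the predicates of $\calP$ are all unate or all supple, then for all $\eps>0$ it is $\NP$-hard under randomized reductions to $(1,s(\calP)+\eps)$-decide $\csp(\calP)$.
\end{named}

We speak of the \emph{unate case} and the \emph{supple case}. The proof passes through a simple kind of test. A \emph{scheme} is a test whose states are values, so that $X_t\subseteq\bits$, and in which every check's $\mu$ has support exactly $P\cap\prod_jX_{t_j}$. A type with a single state is \emph{constant}; such types are allowed only in the unate case. The \emph{Gaussian value} of a scheme is
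\[
\sup_{n,\,(F_t)}\ \E P\bigl(F_{t_1}(G_1),\dots,F_{t_r}(G_r)\bigr).
\]
Here $F_t:\R^n\to[-1,1]$ must be constant if $t$ is, and the expectation is over a random check. The $G_j$ at the nonconstant positions consist of $n$ independent samples of a centered Gaussian vector whose covariance is the correlation matrix of $\mu$.

\begin{lemma}\label{lem:scheme}
For all $\eps>0$ there is an $\eta>0$ such that whenever $\sdp(\calI)\ge1-\eta$, there is a scheme of Gaussian value at most $\opt(\calI)+O(\eps)$.
\end{lemma}

\begin{lemma}\label{lem:depth}
If there is a scheme of Gaussian value $s$, then for all $\eps>0$ there is a repairable test with soundness $s+O(\eps)$.
\end{lemma}

For every $\eta>0$, some instance has $\sdp(\calI)\ge1-\eta$ and $\opt(\calI)\le s(\calP)+\eps$. The two lemmas and Theorem~\ref{thm:repair} therefore give Theorem~\ref{thm:main}.

Both proofs use strings of $S$ digits. For a function of a uniformly random such string, $E_k$ denotes conditional expectation given the first $k$ digits, and $D_k=E_k-E_{k-1}$. The $D_k$ are mutually orthogonal projections.

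\subsection{From an SDP solution to a scheme}

The distributions $\mu_C$ may lie on the boundary of the convex hull of $P$, and there may be no way to enlarge their supports while keeping their means consistent. So we split each variable into many types with slightly different means. We first move the means by $\tau g$, which needs no new tuples and costs only about $\tau^2$ in squared Hellinger distance. We then add noise at a rate between $\tau^2$ and $\tau$, and the first move conceals which rate was used.

\paragraph{Parameters}
Given $\theta>0$, put $S=\lceil\eps^{-2}\rceil$ and $N=\lceil\eps^{-3}\theta^{-1/2}\rceil$, and let $\tau=\tau(\theta)$ be sufficiently small in terms of $r,\eps,\theta$. In this subsection $o(1)$ refers to $\tau\to0$, while $O_*$ and $\Omega_*$ hide factors depending on $r,\eps,\theta$. With $\delta=\tau^{1/(3N+3)}$, define for $w\in[N]$
\[
\gamma_w=\tau\delta^{3w},\qquad \gamma_w^+=\gamma_w/\delta,\qquad \gamma_w^-=\gamma_w\delta .
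\]
Each term of the sequence $\tau,\gamma_1^+,\gamma_1,\gamma_1^-,\gamma_2^+,\dots,\gamma_N^-,\tau^2$ is at most $\delta=o(1)$ times the one before.

To choose $\theta$, let $\theta_1=2^{-r-1}$, $\theta_{i+1}=\tau(\theta_i)^4$, $m=\lceil2^r/\eps\rceil$, and $\eta=\eps\theta_{m+1}$. Take an SDP solution of value at least $1-\eta$. For some $i\le m$, at most an $\eps$ fraction of the $\mu_C$ have an atom with mass in $(\theta_{i+1},\theta_i]$. Set $\theta=\theta_i$. Call $C$ \emph{tidy} if $\mu_C$ has no such atom and gives mass at most $\tau^4$ to violating tuples. All but a $2\eps$ fraction of the constraints are tidy.

Consider a tidy $C$ with predicate $P$. Its atoms of mass above $\theta$ form a nonempty set $Y_C\subseteq P$, and the other atoms have total mass $O(\tau^4)$. Call a variable \emph{settled} if $1-|b_v|<\theta$. The settled coordinates of $C$ are exactly those that are constant on $Y_C$, where they equal $\sgn(b_v)$. An unsettled variable has variance at least $\theta$. Let $V_C$ be the span of the differences of points of $Y_C$.

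In the supple case put $Q=P$, and fix a point $a\in Y_C$ with a releasing order and witnesses $a^1,\dots,a^r$. The vectors $a^j-a$ form a triangular system, so $Q$ affinely spans $\R^r$. In the unate case let $Q$ consist of the points of $P$ that agree with $Y_C$ on the settled coordinates. On the unsettled coordinates, $Q$ contains the point with all literals true together with all its neighbors, so it affinely spans those coordinates.

\begin{center}\framebox{Interior Scheme}\end{center}
\begin{itemize}
\item Independently draw a constraint $C$, the Gaussian vector $g$, and uniform $w\in[N]$ and $k\in[S]$. Condition on the event that $C$ is tidy, $|g_C|\le1/\eps$, and $g_C$ is within distance $\tau$ of $V_C$.
\item In the unate case, a settled $v_j$ gets the constant type $v_j$, with state $\sgn(b_{v_j})$.
\item In the supple case, draw \emph{levels} $\ell_j\in\{0,\dots,r^S-1\}$, written with $S$ digits in base $r$. The first $k-1$ digits are uniform and common to all $j$. The $k$th is the rank of $j$ in the releasing order, counted from $0$. The rest are uniform and independent. A settled $v_j$ gets the type $(v_j,w,\ell_j)$, which differs from $\sgn(b_{v_j})$ with probability $\gamma_w\eps^{2\ell_j}$.
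\item For an unsettled $v_j$, let $z_j=b_{v_j}+\tau g_{v_j}+o_j+n_j$. The $n_j$ are independent and uniform in $[-\gamma_w^-,\gamma_w^-]$, and the offsets $o_j$ come from Claim~\ref{claim:mu}. Let $\bar z_j$ be $z_j$ rounded down to a multiple of $\tau^2$. The type is $(v_j,\bar z_j)$, with mean $\bar z_j$.
\item Output the check with predicate $P$, these types, and a distribution $\mu$ from Claim~\ref{claim:mu}. One $\mu$ is fixed for each choice of $C$, $w$, and types.
\end{itemize}
Since $\E|g_C|^2\le r$ and $\E\,\mathrm{dist}(g_C,V_C)^2=O(\tau^4)$ for tidy $C$, the conditioning discards probability $O(\eps)$.

\begin{claim}\label{claim:mu}
There are offsets $o_j=O(\gamma_w)$, depending only on $C$, $w$, and the levels, for which there is always a distribution $\mu$ on $Q$ with the prescribed marginals such that
\[
\text{\textnormal{(i)} every point of $Q$ has mass }\Omega_*(\gamma_w),\qquad
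\text{\textnormal{(ii)} }\ |\sqrt{\mu}-\sqrt{\mu_C}|^2=O_*(\gamma_w).
\]
\end{claim}
\begin{proof}
Let $\bar\mu$ be $\mu_C$ conditioned on $Y_C$. Mix into it the uniform distribution on $Q$ with weight $\alpha_0=\gamma_w\eps^{2r^S}$. In the supple case, also mix in the witness $a^j$ with a weight $\alpha_j$, for each settled $j$. Choose these weights in reverse releasing order, so that each settled coordinate gets exactly its prescribed marginal. Coordinate $j$ is flipped only by $a^j$, by later witnesses, and by the uniform part. As the levels increase along the order, the last two contribute at most $r\eps^2\cdot\gamma_w\eps^{2\ell_j}$. Hence $0\le\alpha_j\le\gamma_w\eps^{2\ell_j}$. Let $(o_j)_j$ be the mean of this mixture minus the mean of $\bar\mu$.

Next add a signed measure on $Y_C$, of total mass zero and size $O(\tau/\eps)$, whose first moment is $\tau$ times the projection of $g_C$ onto $V_C$. This leaves the settled coordinates alone. The unsettled means are now correct up to $O(\gamma_w^-)$. By affine spanning, a further signed measure on $Q$, of total mass zero and size $O(\gamma_w^-)=o(\alpha_0)$, makes all means exact.

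Points of $Y_C$ now have mass at least $\theta-o(1)$, and the other points of $Q$ have mass at least $\alpha_0/2^{r+1}$. This gives (i). For (ii), the atoms in $Y_C$ have moved by $O_*(\tau)$ and contribute $O_*(\tau^2)$. All other atoms have mass $O(\gamma_w)$ under both measures.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:scheme}]
Fix functions $F_t:\R^n\to[-1,1]$, taking $F_t=0$ for types that never occur. For unsettled $v$, let $F_v(z,G)=F_{(v,\bar z)}(G)$ if $|z-b_v|\le2\tau/\eps$, and $0$ otherwise.

We use the following observation twice. We have $\int\E_G F_v(z,G)^2\,dz\le4\tau/\eps$, while $b_v+\tau g_v$ plus any independent shift has density at most $1/(\tau\sqrt\theta)$. Suppose $M_1,\dots,M_N$ are multipliers in the frequency of $z$ and the Hermite degree of $G$, bounded by $2$. Suppose also that at each point of the spectrum all but one of them are uniformly $o(1)$. Then by Plancherel, for $z$ with such a density,
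\begin{equation}\label{eq:windows}
\E_{w,z,G}\bigl[(M_wF_v)(z,G)^2\bigr]\le\frac{4}{\eps\sqrt\theta}\Bigl(\frac4N+o(1)\Bigr)=O(\eps^2).
\end{equation}
The conditioning in the scheme at most doubles this. We now change the arguments of $P$ in five steps, each of which costs $O(\eps)$.

\emph{Step 1: smoothing.} By (i) and affine spanning, the correlation matrix of $\mu$ has least eigenvalue $\Omega_*(\gamma_w)\ge\gamma_w^-$. So $G_j$ has a summand of variance $\gamma_w^-$ that is independent of everything else. For unsettled $j$, replace $F_{v_j}$ by $H_{v_j}=U_{1-\gamma_w^+}F_{v_j}$. By Fact~\ref{fact:replace}, the cost is controlled by the multiplier $(1-\gamma_w^-)^{d/2}(1-(1-\gamma_w^+)^d)$ on Hermite degree $d$. This is $o(1)$ outside the interval
\[
J_w=[\delta^{1/3}/\gamma_w^+,\ \delta^{-1/3}/\gamma_w^-].
\]
The intervals $J_w$ are disjoint, so \eqref{eq:windows} applies.

\emph{Step 2: settled variables (supple case only).} By multilinearity, using $H_{v_j}$ amounts to evaluating $F_{v_j}$ at a noisy copy $G_j'$ of $G_j$, with independent noise of variance at least $\gamma_w^+$. Two settled coordinates have flip probabilities in ratio at most $\eps^2$, and hence correlation $O(\eps)$. A settled and an unsettled coordinate have correlation $O_*(\sqrt{\gamma_w})$. Consider the settled $G_j$ together with the unsettled $G_j'/\sqrt{\gamma_w^+}$. Their covariance matrix has least eigenvalue at least $\frac12$, and each off-diagonal entry involving a settled coordinate is $O(\eps)$. So the projection of a settled $G_j$ onto the span of the others has variance $O(\eps^2)$. Conditional expectation given the others therefore shrinks mean-zero functions of $G_j$ by a factor $O(\eps)$. By Fact~\ref{fact:replace}, we may replace each settled argument by its mean, which we call $m_{v_j,w}(\ell_j)$.

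\emph{Step 3: restoring the SDP's correlations.} For unsettled $j$, consider the unit vector in $\R^{2^r}$ obtained by multiplying $\sqrt\mu$ pointwise by the standardized $j$th coordinate. The Gram matrix of these vectors is the correlation matrix. By (ii), and because the variances are $\Omega_*(1)$, each is within squared distance $O_*(\gamma_w)$ of the corresponding vector for $\mu_C$. Let $(G_v^*)$ consist of $n$ fresh samples of the standardized vector $(g_v)$, over unsettled $v$. It follows that we can couple $(G_j)_j$ with $(G_{v_j}^*)_j$ so that each pair has correlation $\rho_j\ge1-O_*(\gamma_w)$. The mean square change in $H_{v_j}$ is at most
\[
\max_d\ 2(1-\rho_j^d)(1-\gamma_w^+)^{2d}=O_*(\gamma_w/\gamma_w^+)=o(1).
\]
So we may evaluate $H_{v_j}$ at $G_{v_j}^*$. From now on $\mu$ plays no role.

\emph{Step 4: removing the offsets.} Let $A_x$ average a function of $z$ over $[z-x,z+x]$. After averaging over the independent $n_j$, an unsettled argument is $A_{\gamma_w^-}H_{v_j}$ evaluated at $z=b_{v_j}+\tau g_{v_j}+o_j$. Replace $A_{\gamma_w^-}$ by $A_{\gamma_w^+}A_{\gamma_w^-}$. At frequency $\omega$, the difference has multiplier $\mathrm{sinc}(\gamma_w^-\omega)(1-\mathrm{sinc}(\gamma_w^+\omega))$. This is $o(1)$ unless $|\omega|\in J_w$, so \eqref{eq:windows} applies again. Deleting $o_j$ now changes the argument by at most $|o_j|/\gamma_w^+=o(1)$.

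\emph{Step 5: forgetting the ranks (supple case only).} The levels now appear only in the settled arguments. After averaging over the independent digits, such an argument is $E_km_{v_j,w}$, evaluated at the common digits followed by a rank. Replace it by $E_{k-1}m_{v_j,w}$. This costs at most $\sqrt r\,\|D_km_{v_j,w}\|_2$, whose average over $k$ is at most $\sqrt{r/S}=O(\eps)$.

Finally, undo the conditioning, at a cost of $O(\eps)$. The $j$th argument is now a number in $[-1,1]$ determined by $v_j$ and by $w$, $k$, $g$, $G^*$, and the common digits. These random choices are independent of $C$. Once they are fixed we have a fractional assignment to $\calI$, and by independent rounding its value is at most $\opt(\calI)$.
\end{proof}

\subsection{The Depth Test}\label{sec:depth}

We turn to Lemma~\ref{lem:depth}. Fix a scheme of Gaussian value $s$. Constant types keep their single state and play no part, so we leave their positions out of the notation. From here on, $O_*$ hides factors depending on the scheme.

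Let $N=\lceil\eps^{-2}\rceil$. Choose $\kappa_1$ sufficiently small, and then $\kappa_2>\dots>\kappa_N$ decreasing so quickly that, with $\xi_w=\kappa_w^{1/4}$, the intervals
\begin{equation}\label{eq:intervals}
\bigl[\eps/\xi_w,\ (4/\kappa_w)\ln(1/\eps)\bigr]
\end{equation}
are disjoint. Let $B=S=\lceil4r/\kappa_N\rceil$. A \emph{depth} is a number with $S$ digits in base $B$. A state of type $t$ is now a value drawn from $\nu_t$ together with an independent uniform depth, and $\val$ returns the value.

Given distinct ranks $\rho_j\in\{0,\dots,r-1\}$ for some positions, we draw \emph{staggered depths} for them as follows. Choose $k\in[S]$ and $\omega\in\{0,\dots,B-r\}$ uniformly. The first $k-1$ digits are uniform and common to all positions. The $k$th digit of $d_j$ is $\omega+\rho_j$, and the later digits are uniform and independent. The depths are then ordered as the ranks are. Each has density at most $1+2r/B$ with respect to the uniform distribution.

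Consider a check of the scheme, with distribution $\mu$ and support $Q$. For each $j$ we single out two points of $Q$ that differ only at $j$, the \emph{$j$-pair}.
\begin{itemize}
\item In the supple case, fix a releasing order for every point of $Q$. The $j$-pair extends a released point of $P^j$, whose order ranks the positions other than $j$.
\item In the unate case, order every point with its false literals first. The $j$-pair consists of the point with all literals true and the point with only literal $j$ false. The positions other than $j$ are ranked arbitrarily.
\end{itemize}

\begin{center}\framebox{Depth Test}\end{center}
\noindent Draw a check of the scheme and a uniform $w\in[N]$, and put $\kappa=\kappa_w$. Keep the predicate and the types, and replace $\mu$ by the following distribution $\tilde\mu$ on values $a$ and depths $d$.
\begin{itemize}
\item For each $j$, with probability $\kappa$ use \emph{mode $j$}. Take $a$ from the $j$-pair, with $a_j\sim\nu_{t_j}$. Give the other positions staggered depths, and draw $d_j$ independently with density $\phi_j(a_j,\cdot)$.
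\item Otherwise use \emph{mode $0$}. Draw $a$ so that its overall law is $\mu$, and give all positions staggered depths following the order of $a$.
\end{itemize}

Mode $0$ is well defined because $\kappa$ is small and the pairs lie in the support of $\mu$. It remains to specify $\phi_j$. Outside mode $j$, the value $a_j$ has law $\nu_{t_j}$, and $d_j$ has some conditional density $\psi_j(a_j,\cdot)\le1+2r/B$. We set
\[
\phi_j=\frac{1-(1-\kappa)\psi_j}{\kappa}\ \ge\ 1-\frac{2r}{B\kappa}\ \ge\ \frac12 .
\]
The marginals of $\tilde\mu$ are then exactly right, and they do not depend on $w$. Moreover, $\tilde\mu$ has a mixture component of weight $\kappa/2$ in which the $j$th state has its marginal law and is independent of the other states.

\subsection{Analysis of the Depth Test}

We first show that pairwise statistics barely see the order of the depths. Let $\calK=\frac1S\sum_{k=1}^SE_{k-1}$. This is a positive semidefinite contraction on functions of the depth, and it fixes the constants.

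\begin{claim}\label{claim:cov}
For $i\ne j$ and functions $f,f'$ of unit norm on the states at positions $i$ and $j$,
\[
\E_{\tilde\mu}\bigl[f(a_i,d_i)f'(a_j,d_j)\bigr]=\E_{a\sim\mu}\bigl\langle f(a_i,\cdot),\calK f'(a_j,\cdot)\bigr\rangle+O_*(\sqrt\kappa).
\]
\end{claim}
\begin{proof}
In each nonzero mode, at least one of $d_i,d_j$ has density at most $2$. By Cauchy--Schwarz these modes contribute $O_*(\sqrt\kappa)$.

In mode $0$, fix $a$ and $k$, and put $h=f(a_i,\cdot)$ and $h'=f'(a_j,\cdot)$. Both have norm $O_*(1)$. Averaging over the independent digits replaces $h$ by $E_{k-1}h+D_kh$, and likewise for $h'$. Expand the product. The first term gives $\langle h,E_{k-1}h'\rangle$. The function $D_kh$ sums to zero over the $k$th digit, and $\omega+\rho_i$ misses only $r-1$ values of that digit. The same goes for $h'$, so the two cross terms are $O_*(B^{-1/2})$. The last term is at most $2\|D_kh\|_2\|D_kh'\|_2$, whose average over $k$ is $O_*(1/S)$. Finally, the measure on $a$ contributed by mode $0$ is within $O(\kappa)$ of $\mu$.
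\end{proof}

\begin{lemma}\label{lem:depth-sound}
The Depth Test has soundness $s+O(\eps)$.
\end{lemma}
\begin{proof}
Let $(F_t)$ be a strategy with small low-degree influences. One position at a time, replace $F=F_{t_j}$ by $T_{1-\xi_w}F$. To apply Fact~\ref{fact:replace}, reveal the other strings, the set of coordinates that used the component in which position $j$ is independent, and the entries of $x^j$ outside that set. The squared cost is then at most
\[
\sum_{I\subseteq[R]}(1-\kappa_w/2)^{|I|}\bigl(1-(1-\xi_w)^{|I|}\bigr)^2\|F_I\|_2^2 .
\]
The coefficient is at most $\eps^2$ unless $|I|$ lies in the interval~\eqref{eq:intervals}. So the average of this sum over $w$ is at most $\eps^2+1/N$, and smoothing costs $O(\eps)$ in all.

Next apply Theorem~\ref{thm:invariance} to each of the finitely many checks. Let $e_0=1,e_1,\dots$ be an orthonormal eigenbasis of $\calK$, with eigenvalues $\lambda_l\in[0,1]$, and let $\chi_t$ be the standardized value of type $t$. As our basis we take the functions $e_l(d)$ for $l\ge1$ and $\chi_t(a)e_l(d)$ for $l\ge0$. The resulting Gaussian functions $H_{t,w}$ depend only on $t$ and $w$, and
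\[
\E|\nabla H_{t,w}|^2\le\max_m\ m(1-\xi_w)^{2m}\le1/\xi_w .
\]
By Claim~\ref{claim:cov} and Fact~\ref{fact:interp}, at a cost of $O_*(\sqrt{\kappa_w}/\xi_w)\le\eps$ we may instead sample the Gaussians as follows. At position $j$, those standing for $e_l$ and for $\chi_{t_j}e_l$ are
\[
\sqrt{\lambda_l}\,Z_l+\sqrt{1-\lambda_l}\,Z'_{j,l}
\qquad\text{and}\qquad
\sqrt{\lambda_l}\,G_{j,l}+\sqrt{1-\lambda_l}\,Z''_{j,l}.
\]
Here each $(G_{j,l})_j$ has the correlation matrix of $\mu$, and all variables are otherwise independent standard Gaussians. Indeed, this law has exactly the cross-covariances on the right side of Claim~\ref{claim:cov}.

Fix $w$ and all copies of the shared variables $Z_l$, and average over the private variables $Z'$ and $Z''$. What is left is a function of $G_j$ depending only on the type $t_j$. The expectation of $P$ is therefore at most the Gaussian value $s$.
\end{proof}

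\subsection{Repairing the Depth Test}

Call a tuple of states \emph{legal} if for each $j$ some point of $Q$ differs from $a$ at $j$, and otherwise only at positions of strictly smaller depth.

A test that uses only legal tuples is repairable. To flip a variable in a planted tree, pass to such a point in each of its constraints. This flips some shallower variables, and we continue in their remaining constraints. Since the instance is a tree, no constraint is visited twice. Depths strictly decrease, so we may take $L$ to be twice the number of possible depths.

\begin{proof}[Proof of Lemma~\ref{lem:depth}, supple case]
Mode $0$ is legal by the definition of a releasing order. In mode $j$, position $j$ can be flipped on its own. The other positions can use their witnesses in $P^j$, leaving position $j$ alone. So the test is repairable, and Lemma~\ref{lem:depth-sound} gives its soundness.
\end{proof}

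\begin{proof}[Proof of Lemma~\ref{lem:depth}, unate case]
A false literal can be flipped on its own. A true literal can be flipped by making all the others true. Hence mode $0$ is legal, and it stays legal if true literals are made deeper.

Call $i$ and $j$ \emph{neighbors} if their literals are never both false in $Q$. If no literal is false, all depths are legal. If $j$ is the only false literal, we need just that its neighbors be deeper than $j$. This can fail in mode $j$, so we add a few very deep states.

List the distinct numbers $\nu_t(c)$, over nonconstant types $t$ and values $c$, in increasing order. The \emph{grade} of $(t,c)$ is the place of $\nu_t(c)$ in this list. If $i$ and $j$ are neighbors, then ``$j$ false'' implies ``$i$ true'', and the all-true point has positive mass. So ``$i$ true'' has strictly higher grade than ``$j$ false''.

Choose $p_1<p_2<\dots$, one for each grade, and then $p_0=\kappa_1$, so that every $p_m$ and every ratio $p_{m-1}/p_m$ is sufficiently small in terms of $\eps$ and the scheme. We extend each state by a \emph{mark}. Given its value and digits, a state of grade $m$ is to be marked with probability exactly $p_m$. A marked state keeps its digits, but its depth is declared to be $B^S+m$. After drawing from $\tilde\mu$, we place marks in three rounds.
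\begin{enumerate}
\item If $j$ is the only false literal, mark it with a probability depending on $j$ and $d_j$.
\item If $j$ is false, and either $j$ is marked or the mode is $j$, mark all neighbors of $j$.
\item Mark each remaining true literal $i$ independently, with a probability depending on $i$ and $d_i$.
\end{enumerate}
By the comparison of grades, every resulting tuple is legal.

The probabilities can be chosen to give the right marginals. Let $\beta>0$ be the probability under $\mu$ that $j$ is the only false literal, given that it is false. Tuples with two false literals occur only in mode $0$. So even given $d_j$, this probability is at least $1-(1-\beta)(1+2r/B)\ge\beta/2$. For a false literal of grade $m$, round~1 thus needs a probability of only $O_*(p_m)$. Next take a true literal $i$ of grade $m$, and condition on $d_i$. Each mode $j\notin\{0,i\}$ has probability $O_*(\kappa)$, so round~2 marks $i$ with probability $O_*(p_{m-1})<p_m$. Round~3 supplies the remainder, using a probability of at most $p_m$.

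It remains to see that the marks do not help a strategy. We average its functions over the marks, one position at a time, first for marks on true literals and then for marks on false ones. In one such step, let $Y$ be the state at the given position with the relevant mark erased. Let $Z$ be the other states, without the marks already averaged out. When $Y$ admits such a mark and has grade $m$, we have
\[
\E\bigl[\Pr[\text{mark}\mid Y,Z]^2\bigm|Y\bigr]=O_*(p_{m-1}+p_m^2)\le\eps^2p_m(1-p_m).
\]
For a true literal, this is seen by also revealing whether round~2 marked it. For a false literal, the marks on true literals are already gone, so the inner probability is always $O_*(p_m)$.

Let $\zeta$ be the mark standardized given $Y$. Then, given $Y$, the variable $\E[\zeta\mid Y,Z]$ has mean zero and variance at most $\eps^2$. The difference between a function and its average over the marks has the form $\sum_{I\ne\emptyset}f_I(Y_1,\dots,Y_R)\prod_{i\in I}\zeta_i$. By orthogonality, its conditional expectation given all the $Y_i$ and $Z_i$ has norm at most $\eps$. By Fact~\ref{fact:replace}, removing all marks costs $O(\eps)$. Averaging does not increase influences, and it leaves a strategy for the Depth Test. Lemma~\ref{lem:depth-sound} now completes the proof.
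\end{proof}

\section{Hardness of bounded-degree games}\label{sec:games}

Both parts of Theorem~\ref{thm:games} use a test of the following form. There are two types, left and right, with the same uniformly weighted state set $X$. A finite group $\Gamma$ acts on $X$ and on both label sets. The two maps $\val$ commute with these actions, and every orbit of labels has size at least $|\Gamma|/2$. We are also given a relation $Q$ between left and right labels, and a symmetric Markov operator $W$ on $X$ with norm $\rho<1$ on mean-zero functions.

\begin{center}\framebox{Expander Test}\end{center}
\begin{itemize}
\item Draw independent uniform $\sigma,\sigma'\in\Gamma$. The predicate is $\{(\sigma a,\sigma'b):(a,b)\in Q\}$.
\item The distribution $\mu$ is that of $(\sigma x,\sigma'y)$, where $x$ is uniform and $y$ is one step of $W$ from $x$.
\end{itemize}

\begin{lemma}\label{lem:expander}
If $Q$ has degree $d$ and there are $|\Gamma|$ left labels, the Expander Test has soundness $5d\,|\Gamma|^{-(1-\rho)/(1+\rho)}$.
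\end{lemma}
\begin{proof}
Given a strategy $(F,F')$, let $\bar F(x)=\E_\sigma\sigma^{-1}F(\sigma x)$, and define $\bar F'$ likewise. By convexity this does not increase influences. For uniform $x$, the string $\sigma x$ is independent of $\sigma$. Hence $\bar F$ and $\bar F'$ output each label with probability at most $2/|\Gamma|$. By Theorem~\ref{thm:dmr}, the value is
\[
\sum_{(a,b)\in Q}\langle\bar F_a,W^{\otimes R}\bar F'_b\rangle\le d|\Gamma|\bigl((2/|\Gamma|)^{2/(1+\rho)}+\eps\bigr),
\]
and $\eps$ may be taken as small as we like.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:games}]
For degree $3$, take a Cayley graph of $\Gamma$ from an infinite family of cubic expanders~\cite{Mor94}. The left labels are its vertices, the right labels are its edges, and $Q$ is incidence. Cut every edge into four segments. Let $X$ be the set of segments, two being adjacent if they share an endpoint. The left value of a segment is the nearest vertex, and its right value is the edge containing it. Let $W$ move to each adjacent segment with probability $\frac16$ and otherwise stay put. The graph on $X$ has bounded degree and inherits constant edge expansion. By Cheeger's inequality and laziness, $\rho$ is bounded away from $1$ uniformly in $\Gamma$.

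Segments at distance at most $2$ have incident values, while the test uses only pairs at distance at most $1$. This slack makes the test repairable. Root a planted tree at $u$, and move the state of $u$ to a segment with the desired value. Suppose a variable's state has moved by $m\ge1$ steps. Elements of $\Gamma$ are isometries, so once $\sigma$ and $\sigma'$ are undone, each child's state is within $m+1$ of the new one. Moving the child by at most $m-1$ steps brings it within $2$. Thus $L=2\,\mathrm{diam}(X)$ works. Lemma~\ref{lem:expander} and Theorem~\ref{thm:repair} give the first claim, with $q=\frac32|\Gamma|$.

For the second claim, take a prime $p\equiv1\pmod4$ with $25\alpha^{-2}\le p=O(\alpha^{-2})$. By~\cite{LPS88}, for infinitely many primes $\ell$ the group $\Gamma=\mathrm{PSL}_2(\ell)$ has a symmetric set $\Lambda$ of $p+1$ elements for which the walk $x\mapsto\lambda x$, $\lambda\in\Lambda$, has $\rho\le2\sqrt p/(p+1)$. Let $W$ be this walk. States and labels are elements of $\Gamma$, which acts on the left, and $\val$ is the identity. Let $\Lambda_0$ consist of the identity and the four elementary matrices with off-diagonal entry $\pm1$; these generate $\Gamma$. Put $Q=\{(a,b):b\in\Lambda a\Lambda_0\}$, which has degree at most $5(p+1)$.

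To repair a planted tree, write the desired value of $u$ as its planted value times a word in $\Lambda_0$ of length less than $|\Gamma|$. For a variable $i$ constraints away from $u$, multiply its planted value on the right by this word with its last $i$ letters removed. The multipliers of adjacent variables differ by an element of $\Lambda_0$, so every constraint holds. Finally, $(1-\rho)/(1+\rho)\ge1-4/\sqrt p\ge1-\frac45\alpha$. For large $q=|\Gamma|$, the soundness is therefore below $q^{-1+\alpha}$.
\end{proof}

\section{Hardness from repairable tests}\label{sec:reduction}

In this section we prove Theorem~\ref{thm:repair}. In the ``yes case'' of Theorem~\ref{thm:ug}, the violated edges might fill a small region of the graph, where no local repair is possible. We begin by ruling this out.

For a set $\mathcal E$ of directed edges, define an operator on $L^2(\mathsf p)$ by $W_{\mathcal E}f(u)=\E[\mathbf 1[e\in\mathcal E]f(v)]$, where $e=(u,v)$ is a random edge leaving $u$. Its norm is monotone and subadditive in $\mathcal E$. Suppose that from every vertex, $\mathcal E$ is taken with probability at most $\alpha$ and its reversal with probability at most $\beta$. Then $\|W_{\mathcal E}\|\le\sqrt{\alpha\beta}$ by Cauchy--Schwarz.

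\begin{lemma}\label{lem:spread}
For all $\lambda,\delta>0$ there is an $R$ for which it is $\NP$-hard to distinguish unique games that have a labeling whose set $\mathcal E$ of violated edges satisfies $\|W_{\mathcal E}\|\le\lambda$ from those of value at most $\delta$. The vertex weights are at least inverse polynomial.
\end{lemma}
\begin{proof}
Start with a game from Theorem~\ref{thm:ug}, on $R_0$ labels. A vertex of the new game is a $k\times m$ array of old vertices. In one step, each row is independently redrawn from $\mathsf p^m$ with probability $p$. Otherwise, one uniformly chosen entry of the row moves along a random edge. A new edge records all these choices, and the walk is reversible. A label is a pair $(i,\ell)\in[k]\times[R_0]^m$. An edge's permutation fixes $(i,\ell)$ if row $i$ was redrawn. Otherwise it applies the old permutation traversed in row $i$ to the corresponding coordinate of $\ell$.

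Suppose the old value is at most $\delta_0$, and take two labelings of the new game. The row named by the first label is redrawn with probability $p$. Now fix a row $i$ that is not redrawn, and condition on everything except the old edge traversed in it. The relevant coordinates of the two labels then form a pair of labelings of the old game. Summing over $i$, the new value is at most $p+k\delta_0$.

Suppose instead that an old labeling violates at most an $\eps_0$ fraction of the edges. Call an old vertex \emph{poor} if more than a $\sqrt{\eps_0}$ fraction of its edges are violated, and call a row \emph{clean} if it has no poor entry. If $m\sqrt{\eps_0}\le\frac12$, a random row is clean with probability at least $\frac12$. Let $i(U)$ be the first clean row of the array $U$, or $\infty$ if there is none. Label $U$ by $i(U)$ and the old labels of that row, or arbitrarily if $i(U)=\infty$. Up to reversal, every violated edge $(U,V)$ is of one of four kinds.
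\begin{itemize}
\item $i(U)=i(V)<\infty$, and this row is redrawn or traverses a violated edge. From either end this has probability at most $p+\sqrt{\eps_0}$.
\item $i(V)<i(U)$, and row $i(V)$ is redrawn. From $V$ this has probability at most $p$.
\item $i(V)<i(U)$, and row $i(V)$ is not redrawn. Then some row of $U$ has exactly one poor entry, and that entry moves. From $U$ this has probability at most $k/m$.
\item $i(U)=i(V)=\infty$. From either end this has probability at most $(1-p/2)^k$.
\end{itemize}
Hence
\[
\|W_{\mathcal E}\|\le p+\sqrt{\eps_0}+2\sqrt p+2\sqrt{k/m}+(1-p/2)^k .
\]
Choosing $p,k,m,\eps_0,\delta_0$ in this order proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:repair}]
Let the test have parameters $K,\iota,L$, and let $q\ge2$ bound the number of values. Put
\[
D=\Bigl\lceil\frac{2|\calT|\ln q}{\eps^2}\Bigr\rceil,\quad
\Delta=2r^2D,\quad
\ell=2L+6,\quad
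\lambda=(4\Delta^6)^{-(\ell+1)},\quad
\delta=\frac{\eps\iota^2}{8K|\calT|}.
\]
Take a unique game from Lemma~\ref{lem:spread}. None of these constants depends on its label set size $R$.

For each vertex $v$, type $t$, and $x\in X_t^R$, create $\lceil M\mathsf p(v)\nu_t^R(x)\rceil$ variables, the \emph{clones} of $(v,t,x)$. Here $M$ is polynomially large and chosen so that $M\mathsf p(v)\nu_t^R(x)\ge\sqrt M$ always. There are at most $2|\calT|M$ variables in all. Draw $DM$ constraints independently, as follows.\footnote{If the test has irrational probabilities, round them once $R$ is fixed, so that the probability of each constraint changes by a factor within $1\pm\eps$. This adds at most $\eps$ to the soundness, and the factor $2$ in $\Delta$ absorbs it in the counts below.}
\begin{itemize}
\item Draw $u\sim\mathsf p$ and independent edges $e_j=(u,v_j)$ for $j\in[r]$.
\item Draw a check $(P,t_1,\dots,t_r,\mu)$ and $(x^1,\dots,x^r)\sim\mu^R$.
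\item Apply $P$ to independent uniform clones of $(v_j,t_j,\pi_{e_j}x^j)$, where $(\pi x)_{\pi(i)}=x_i$.
\end{itemize}

Let $h=\lfloor\log M/(4\log\Delta)\rfloor$. A given position of a constraint equals a given variable with probability at most $1/M$. Conditioned on everything but the choice of clone, it does so with probability at most $1/\sqrt M$. So the expected number of cycles through $i$ constraints in the incidence graph is at most
\[
(DM)^ir^{2i}M^{-(i-1)}M^{-1/2}\le\sqrt M\,\Delta^i .
\]
Delete every constraint that lies on a cycle with at most $h$ constraints. With probability $1-o(1)$ this removes $o(M)$ constraints. We output the rest, whose incidence graph has girth greater than $2h$.

\paragraph{Completeness}
Let $A$ be a labeling whose violated edges satisfy $\|W_{\mathcal E}\|\le\lambda$. Give each clone of $(v,t,x)$ the state $x_{A(v)}$. Give each constraint the tuple of states $(x^j_{A(u)})_j$, which lies in the support of its $\mu$. Call the $j$th incidence edge of a constraint \emph{bad} if $e_j$ is violated, and \emph{good} otherwise. The states at the two ends of a good edge agree.

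We first show that with probability $1-o(1)$,
\begin{equation}\label{eq:nopath}
\text{no path of $2h$ edges starting at a variable has $h/(\ell+1)$ or more bad edges.}
\end{equation}
Fix $h$ distinct constraint indices, an entry and an exit position in each, and a set $J$ of places along the path. In one constraint, the vertices of the unique game at the entry position, at $u$, and at the exit position form a two-step stationary walk. The type and string at the entry position are independent of this walk, because $\nu_t^R$ is invariant under permutations. So the probability that the entry position is a given clone at $v$, and that the walk is a given one from $v$, is at most $1/M$ times the probability of that walk conditioned on starting at $v$.

Exposing the constraints in order, we find that they form a path that is bad at all places of $J$ with probability at most
\[
M^{-(h-1)}\langle\mathbf 1,W_1W_2\cdots W_{2h}\mathbf 1\rangle\le M^{-(h-1)}\lambda^{|J|}.
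\]
Here $W_i=W_{\mathcal E}$ for $i\in J$, and otherwise $W_i$ is the full walk operator. The expected number of paths contradicting~\eqref{eq:nopath} is therefore at most $M(4\Delta\lambda^{1/(\ell+1)})^h=M\Delta^{-5h}=o(1)$.

Assume~\eqref{eq:nopath}. A \emph{configuration} gives a value to each variable and a satisfying tuple to each constraint, using only values in the sets $\val(X_t)$. It \emph{respects} an incidence edge if the two ends agree. The planted configuration respects all good edges. From now on, distances are measured in the graph of good edges. We prove by induction on $|\mathcal B|$ that for every set $\mathcal B$ of bad edges,
\begin{quote}
some configuration respects $\mathcal B$ and all good edges, and is planted at every node at distance more than $L+2$ from the endpoints of $\mathcal B$.
\end{quote}
Taking $\mathcal B$ to be all the bad edges then gives a satisfying assignment.

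Let $\mathcal B$ be nonempty. Some $e\in\mathcal B$ has an endpoint $z$ at distance more than $\ell$ from the endpoints of all other edges in $\mathcal B$. For if not, we could cross an edge of $\mathcal B$, follow a shortest good path of length at most $\ell$ to a different one, cross that, and continue forever. This walk never backtracks, so by the girth bound any $2h$ consecutive edges of it form a path. Such a path has at least $\lfloor2h/(\ell+1)\rfloor$ bad edges, contradicting~\eqref{eq:nopath}. By the girth bound again, $z$ is also at distance more than $\ell$ from the other endpoint $z'$ of $e$.

Take the configuration for $\mathcal B\setminus\{e\}$. It is planted on the ball of radius $L+4$ around $z$, and this ball is a tree. Wherever a constraint in the ball has a position that is not an edge of the ball, attach a new leaf variable with the state from the constraint's tuple. We obtain a planted tree. Let $u$ be $z$ if $z$ is a variable, and otherwise the new leaf in the position of $e$. Use repairability to give $u$ the value that $z'$ currently requires, and copy the resulting values and tuples onto the ball. Only nodes within distance $L+2$ of $z$ change. So the good edges and $\mathcal B\setminus\{e\}$ are still respected, and now $e$ is too. This completes the induction.

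\paragraph{Soundness}
This is the standard decoding argument~\cite{KKMO07,Rag08}. Fix an assignment, and let $F_{v,t}(x)$ be the distribution of its values on the clones of $(v,t,x)$. Define $\bar F_{u,t}(x)=\E_{e=(u,v)}F_{v,t}(\pi_ex)$. The probability that a freshly drawn constraint is satisfied is the average over $u$ of the value of the strategy $(\bar F_{u,t})_t$.

Suppose this exceeds $s+\eps$. Then for at least an $\eps$ fraction of the vertices $u$, there are $t$ and $i$ with $\Inf_i^{\le K}(\bar F_{u,t})>\iota$. Set $A(u)=i$. By convexity, at least an $\iota/2$ fraction of the edges $e=(u,v)$ have $\Inf_{\pi_e(i)}^{\le K}(F_{v,t})\ge\iota/2$. Each $v$ has at most $2K|\calT|/\iota$ coordinates with such an influence for some type; let $A'(v)$ be a random one of them. The unique game then has value at least $\eps\iota^2/(4K|\calT|)>\delta$.

So in the ``no case'', each assignment satisfies a fresh constraint with probability at most $s+\eps$. By Hoeffding's inequality, the probability that some assignment satisfies more than an $s+2\eps$ fraction of the sample is at most $q^{2|\calT|M}e^{-2\eps^2DM}=o(1)$. After the deletions, the optimum is below $s+3\eps$. Rescaling $\eps$ finishes the proof.
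\end{proof}

\end{document}
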